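\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint,enumerate,palatino}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{|#1|}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\title[The exponents of bounded bi-commutators]{Off-diagonal estimates for bi-commutators: the possible sets of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
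We determine on which sets of exponents a bi-commutator of Hilbert transforms
\[
[H_2,[b,H_1]]\colon L^{p_1}L^{p_2}\to L^{q_1}L^{q_2},\qquad 1<q_i\le p_i<\infty,
\]
can be bounded. The outer exponents matter only through $1/q_1-1/p_1$. Beyond this, interpolation and duality are the only constraints: every closed set that obeys these three rules occurs for some smooth $b$. In particular, and in contrast to the classical commutators, the $L^p$ boundedness of a bi-commutator depends on $p$.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

The classical commutators $[b,T]f=bTf-T(bf)$ depend on the integrability exponents in a rigid way. Let $T$ be a non-degenerate Calder\'on--Zygmund operator on $\R^d$. The work of Nehari \cite{Ne}, Coifman, Rochberg and Weiss \cite{CRW}, Janson \cite{Ja} and Hyt\"onen \cite{Hy} gives
\[
\Norm{[b,T]}{L^p\to L^q}\sim
\begin{cases}
\Norm{b}{\dot C^{0,\alpha}}, & p<q,\quad \alpha=d(1/p-1/q),\\
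\Norm{b}{\BMO}, & p=q,\\
\inf_{c}\Norm{b-c}{L^r}, & p>q,\quad 1/r=1/q-1/p.
\end{cases}
\]
Thus only the difference $1/q-1/p$ matters. Oikari \cite{Oi} studied $[b,T]\colon L^{p_1}L^{p_2}\to L^{q_1}L^{q_2}$ for bi-parameter singular integrals $T$ and characterized boundedness in seven of the nine cases. Again, every condition involves only the differences $1/q_i-1/p_i$.

As pointed out in \cite{Oi}, the harder operator is the bi-commutator $[T_2,[b,T_1]]$, where $T_i$ acts on the $i$th variable. Airta, Hyt\"onen, Li, Martikainen and Oikari \cite{AHLMO} characterized its boundedness in four cases, each of which has $p_i<q_i$ for some $i$. When $q_i\le p_i$ for both $i$, the following conditions are known to be sufficient, see \cite{AHLMO,FS}. Here $1/r_i=1/q_i-1/p_i$, and a dot indicates a space taken modulo constants.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{c|c|c}
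 & $p_1=q_1$ & $p_1>q_1$\\ \hline
$p_2=q_2$ & $b\in\BMO_{\mathrm{prod}}$ & $b\in \dot L^{r_1}_{x_1}(\BMO_{x_2})$\\ \hline
$p_2>q_2$ & $b\in\BMO_{x_1}(\dot L^{r_2}_{x_2})$ & $b\in\dot L^{r_1}_{x_1}(\dot L^{r_2}_{x_2})$
\end{tabular}
\end{center}
Matching lower bounds were left open in these four cases. Whatever the correct conditions might be, the earlier results suggest that they depend only on $r_1$ and $r_2$.

We show that this is true in the outer variable and fails as badly as possible in the inner one. Let $H_i$ be the Hilbert transform in the variable $x_i$ of $\R^2$. Put $p=(p_1,p_2)$, $q=(q_1,q_2)$ and
\[
C_b=[H_2,[b,H_1]],\qquad N_{p,q}(b)=\Norm{C_b}{L^{p_1}_{x_1}L^{p_2}_{x_2}\to L^{q_1}_{x_1}L^{q_2}_{x_2}}.
\]
We identify $(p,q)$ with the point $(1/p_1,1/p_2,1/q_1,1/q_2)$ of $\R^4$. The \emph{type set} of $b$ is the part of
\[
\calR=\{(p,q)\colon 1<q_i\le p_i<\infty,\ i=1,2\}
\]
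on which $N_{p,q}(b)<\infty$.

\begin{thm}\label{thm:main}
The type set of every symbol $b$ has the following properties.
\begin{enumerate}[(i)]
\item It is convex.
\item It is invariant under the duality $(p,q)\mapsto(q',p')$.
\item Membership in it depends on $(p_1,q_1)$ only through $1/q_1-1/p_1$.
\end{enumerate}
Conversely, every relatively closed set $\calC\subset\calR$ with these three properties is the type set of a real-valued function $b\in C^\infty(\R^2)$.
\end{thm}

\begin{cor}\label{cor:main}
\begin{enumerate}[(1)]
\item For each $2\le s<\infty$ there is a smooth $b$ such that $C_b$ is bounded on $L^{p_1}L^{p_2}$ if and only if $s'\le p_2\le s$. In particular, a bi-commutator can be bounded on $L^2(\R^2)$ and on no other $L^t(\R^2)$, $1<t<\infty$.
\item For each $(p,q)\in\calR$ there is a smooth $b$ with $N_{p,q}(b)<\infty$ such that $C_b$ is unbounded for some other exponents with the same $r_1$ and $r_2$. Hence there is no choice of exponents for which the condition in the table is necessary.
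\end{enumerate}
\end{cor}

The dependence on the exponent is not special to the Hilbert transform.

\begin{thm}\label{thm:multipliers}
Let $d_1,d_2\ge1$. There are bounded smooth functions $a_n$ on $\R^{d_1}\times\R^{d_2}$ with the following property. Let $T_i$ be a Fourier multiplier on $\R^{d_i}$ whose symbol is non-constant, homogeneous of degree zero and smooth away from the origin. Then, for all $1<s<\infty$, $\eps>0$ and large $n$,
\[
n^{\abs{1/2-1/s}}\lesssim\Norm{[T_2,[a_n,T_1]]}{L^s\to L^s}\lesssim_\eps n^{\abs{1/2-1/s}+\eps}.
\]
\end{thm}

Commutator lower bounds are dual to factorization theorems. Let $H^{s_1}\odot H^{s_2}$ consist of the sums $\sum_kf_kg_k$ with $\sum_k\Norm{f_k}{H^{s_1}}\Norm{g_k}{H^{s_2}}<\infty$. In one variable this is the Hardy space $H^t$ with $1/t=1/s_1+1/s_2$. In two variables only the trivial inclusions survive.

\begin{thm}\label{thm:factor}
Let $1<s_1\le s_2<\infty$, $1/s_1+1/s_2\le1$ and $1\le t<\infty$. Then $H^t(\T^2)\subset H^{s_1}(\T^2)\odot H^{s_2}(\T^2)$ if and only if $t\ge s_1$.
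\end{thm}

Necessity of product BMO on the diagonal was asserted by Ferguson and Lacey \cite{FL}, and for Riesz transforms in \cite{LPPW}. The proof in \cite{FL} has a gap, see \cite{AHLMO,HTV}. Bampouras and Perfekt \cite{BaP} recently recovered the conclusion for Schatten class operators. The results above are incompatible with the lower bounds of \cite{FL,LPPW}, and they also rule out replacing product BMO by any other space that is independent of the exponent. The closest earlier phenomenon concerns rectangular BMO, which lacks a John--Nirenberg inequality, see R.~Fefferman \cite{Fe} and Blasco and Pott \cite{BlP}. Those examples go back to Carleson \cite{Ca}. They do not give bounded bi-commutators.

Property (iii) is proved by the classical device of moving an outer function from one argument of a Hankel form to the other. The converse part of Theorem \ref{thm:main} rests on one family of symbols, whose norms we compute for all exponents at once. Several of its ingredients are borrowed. Critical percolation on a tree was used to produce heavily overlapping sets by Bateman and Katz \cite{BK}. Very lacunary frequencies imitate independent variables, as in Bourgain \cite{Bo}. Functions of $z\bar w$ appear in counterexamples for big Hankel operators, see \cite{BT,Fer}.

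We do not give an intrinsic description of the symbols with $N_{p,q}(b)<\infty$ for a fixed $(p,q)\in\calR$. Nor do we treat the remaining case $p_1>q_1$, $p_2<q_2$ of \cite{AHLMO}, except that Proposition \ref{prop:outer} applies to it.

\subsection{Bi-commutators}
The \emph{spectrum} of a tempered distribution is the support of its Fourier transform, normalized so that $e^{ix\cdot\xi}$ has spectrum $\{\xi\}$. For $\sigma\in\{\pm1\}^2$ let $P_\sigma$ be the Fourier projection onto the quadrant $\{\sigma_1\xi_1\ge0,\ \sigma_2\xi_2\ge0\}$. Let $\calS_\sigma$ consist of the Schwartz functions with spectrum in this quadrant. We abbreviate $\sigma=(1,1)$ by $+$.

The space $\calS_0=\sum_\sigma\calS_\sigma$ is invariant under $H_1$ and $H_2$. Hence the bilinear pairing $\pair{C_bf}{g}$ makes sense for all tempered distributions $b$ and all $f,g\in\calS_0$. If $f\in\calS_\sigma$ and $g\in\calS_\tau$, it equals $(\sigma_1+\tau_1)(\sigma_2+\tau_2)\pair{b}{fg}$. Therefore
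\begin{equation}\label{eq:hankel}
\pair{C_bf}{g}=4\sum_\sigma\sigma_1\sigma_2\pair{b}{P_\sigma f\cdot P_\sigma g},\qquad f,g\in\calS_0.
\end{equation}
We understand $N_{p,q}(b)$ as the best constant in $\abs{\pair{C_bf}{g}}\le N\Norm{f}{p}\Norm{g}{q'}$ for $f,g\in\calS_0$. Let $N^\sigma_{p,q}(b)$ be the best constant in $\abs{\pair{b}{fg}}\le N\Norm{f}{p}\Norm{g}{q'}$ for $f,g\in\calS_\sigma$. The projections $P_\sigma$ are bounded on the mixed-norm spaces with exponents in $(1,\infty)$, see \cite{BCP}, so that
\begin{equation}\label{eq:equiv}
N_{p,q}(b)\sim\max_\sigma N^\sigma_{p,q}(b).
\end{equation}
The space $\calS_0$ is dense in the intersection of any two of these mixed-norm spaces. The Riesz--Thorin theorem for mixed norms \cite{BeP} then shows that $N_{p,q}(b)$ is log-convex in $(1/p_1,1/p_2,1/q_1,1/q_2)$. This proves (i) of Theorem \ref{thm:main}. Since \eqref{eq:hankel} is symmetric in $f$ and $g$, we also have (ii).

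\subsection{Basic notation}
We write $\Norm{f}{p}$ for the norm of $L^{p_1}_{x_1}L^{p_2}_{x_2}$, and $q'=(q_1',q_2')$. The norm of $L^2(\R^2)$ is $\|f\|$. Also $\T=\R/2\pi\mathbb Z$, and $\fint$ denotes an average. Implicit constants may depend on the exponents and on the operators, but never on the parameter $n$. We use the coordinates
\[
\rho_i=\frac1{q_i}-\frac1{p_i},\qquad \delta=\frac1{p_2}+\frac1{q_2}-1.
\]
On $\calR$ we have $0\le\rho_i<1$ and $\abs\delta<1-\rho_2$. Duality preserves $\rho_1,\rho_2$ and changes the sign of $\delta$.

We need two facts about one-parameter BMO, see \cite[Chapter VI]{Ga}. The first is Fefferman's inequality
\begin{equation}\label{eq:fefferman}
\Big|\int_\R uF\Big|\lesssim\Norm{u}{\BMO}\Norm{F}{L^1}
\end{equation}
for bounded $u$ and integrable $F$ with spectrum in $[0,\infty)$. It also holds on $\T$ if $u$ has mean zero. The second is that
\begin{equation}\label{eq:JN}
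\Norm{u}{\BMO}+\fint_\T\abs u\le A\quad\Longrightarrow\quad\fint_\T\abs u^t\lesssim_tA^{t-1}\fint_\T\abs u,\qquad1\le t<\infty,
\end{equation}
with a constant that is locally bounded in $t$. To see this, make the Calder\'on--Zygmund decomposition at height $2A$. Outside the stopping intervals $\abs u\le2A$. These intervals have total length $\lesssim A^{-1}\int_\T\abs u$, and on each of them the average of $\abs u^t$ is $\lesssim_t A^t$ by the John--Nirenberg inequality.

\section{The outer exponents}

Together with \eqref{eq:equiv}, the following proposition gives (iii) of Theorem \ref{thm:main}.

\begin{prop}\label{prop:outer}
Let $b$ be a tempered distribution and let all exponents lie in $(1,\infty)$. If $\tilde p_2=p_2$, $\tilde q_2=q_2$ and $1/\tilde q_1-1/\tilde p_1=1/q_1-1/p_1$, then
\[
N^\sigma_{\tilde p,\tilde q}(b)\le9N^\sigma_{p,q}(b)\qquad\text{for every }\sigma.
\]
\end{prop}

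\begin{proof}
Let $f,g\in\calS_\sigma$ with $\Norm{f}{\tilde p}=\Norm{g}{\tilde q'}=1$, and put
\[
u(x_1)=\Norm{f(x_1,\cdot)}{L^{p_2}},\qquad v(x_1)=\Norm{g(x_1,\cdot)}{L^{q_2'}},\qquad W_0=u^{\tilde p_1}+v^{\tilde q_1'}.
\]
The function $W_0$ is continuous, decays rapidly and has integral $2$. For a small $c>0$, approximate the compactly supported continuous function $\log^+((1+x_1^2)W_0/c)$ from above by a real $\gamma\in C_c^\infty(\R)$. This can be done so that
\[
W:=\frac{c\,e^{\gamma}}{1+x_1^2}\ge W_0,\qquad\int_\R W\le3.
\]
Let $\vartheta=1/p_1-1/\tilde p_1=1/\tilde q_1'-1/q_1'$ and
\[
F(x_1)=c^\vartheta(x_1+i)^{-2\vartheta}e^{\vartheta(\gamma+iH\gamma)(x_1)},\qquad\text{so that }\abs F=W^\vartheta.
\]
The functions $F$ and $1/F$ are smooth with polynomially bounded derivatives. They extend holomorphically, with polynomial growth, to the upper half-plane. If $\sigma_1=1$, multiplication by either of them therefore preserves $\calS_\sigma$. If $\sigma_1=-1$, we replace $F$ by $\bar F$.

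Since $u\le W^{1/\tilde p_1}$ and $v\le W^{1/\tilde q_1'}$, we have $\abs Fu\le W^{1/p_1}$ and $v/\abs F\le W^{1/q_1'}$. Hence
\[
\abs{\pair{b}{fg}}=\abs{\pair{b}{(Ff)(g/F)}}\le N^\sigma_{p,q}(b)\Norm{Ff}{p}\Norm{g/F}{q'}\le9N^\sigma_{p,q}(b).\qedhere
\]
\end{proof}

\section{A branching symbol in the bi-parameter setting}

For each $n\ge2$ we build a trigonometric polynomial $B=B_n$. It has $L^2$ norm about $1$, but it lives essentially on a set of measure $1/n$. Nevertheless, its Hankel form is bounded on $L^2$ uniformly in $n$.

\subsection{The construction}
Let $\phi$ be a Fej\'er mean, of degree at most $D$, of the indicator of a half of $\T$. Then $0\le\phi\le1$ and $\fint\phi=1/2$. The number $\mu=\fint\phi^2\le1/2$ tends to $1/2$ as $D\to\infty$. Fix $D\ge n$ so large that
\begin{equation}\label{eq:mu}
1-1/n\le(2\mu)^n\le1,
\end{equation}
and put $K=100D$.

Consider the words $v$ in the letters $0,1$ of length $0\le\abs v\le n$. The words of length $n$ are the \emph{leaves}, and the letter $j$ always denotes a leaf. We write $u\preceq v$ if $u$ is a prefix of $v$, and $u\prec v$ if it is a proper prefix. The longest common prefix of $u$ and $v$ is $u\wedge v$.

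Let $<_1$ be the lexicographic order in which $0$ precedes $1$, and $<_2$ the one in which $1$ precedes $0$. In both, a word precedes its extensions. Two words neither of which is a prefix of the other are ordered oppositely by $<_1$ and $<_2$. It follows that
\begin{align}
&v\preceq j,\quad v\le_iy\le_ij\quad\Longrightarrow\quad v\preceq y,\label{eq:tree1}\\
&y_1\le_1j,\quad y_2\le_2j\quad\Longrightarrow\quad y_1\wedge y_2\preceq j.\label{eq:tree2}
\end{align}
If $v$ is the $k$th word in the order $<_i$, put $M^i_v=K^k$. Define
\[
\theta_v=M^1_vx_1-M^2_vx_2,\qquad\beta_v=\prod_{u\prec v}\phi(\theta_u),\qquad w_v=\beta_v^2,
\]
and
\begin{equation}\label{eq:B}
B=\sum_j\beta_je_j,\qquad e_j=e^{i(M^1_jx_1+M^2_jx_2)}.
\end{equation}
One may think of $\beta_v$ as the indicator of the event that $v$ is alive in a critical branching process. The minus sign in $\theta_v$, as against the plus sign in $e_j$, is essential.

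If the integers $k_u$ satisfy $\abs{k_u}\le2D$, then
\begin{equation}\label{eq:lacunary}
\Big|\sum_{u<_iv}k_uM^i_u\Big|\le\frac{2D}{K-1}M^i_v\le\frac{M^i_v}{40}.
\end{equation}
So $\beta_v$ and $w_v$ have spectrum in $\{\abs{\xi_i}\le M^i_v/40,\ i=1,2\}$. Moreover, if not all $k_u$ vanish, then the $x_i$-frequency of $\exp(i\sum_uk_u\theta_u)$ has modulus at least $\frac{39}{40}M^i_y$, where $y$ is the $<_i$-last word with $k_y\ne0$. This has two consequences.

First, take a trigonometric polynomial in the variables $\theta_u$ of degree at most $2D$ in each. For fixed $x_1$, its mean over $x_2\in\T$ is its constant term. It can thus be computed as if the $\theta_u$ were independent and uniformly distributed.

Second, if $u\preceq v$ and $G\in L^1(\R^2)$ has spectrum in $\{\abs{\xi_i}\le M^i_u/2\}$ for one index $i$, then
\begin{equation}\label{eq:average}
\int w_vG=\mu^{\abs v-\abs u}\int w_uG.
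\end{equation}
Indeed, only the constant term of $\prod_{u\preceq y\prec v}\phi^2(\theta_y)$ contributes when this product is integrated against $w_uG$. For $i=2$ the same holds with $x_1$ fixed and $G\in L^1(\R)$.

\subsection{The Hankel form}
Let $S^i_v$ and $\Delta^i_v$ be the Fourier projections on $L^2(\R^2)$ onto
\[
\{0\le\xi_i<M^i_v/4\}\qquad\text{and}\qquad\{M^i_v/4\le\xi_i<KM^i_v/4\},
\]
respectively, and let $S_v=S^1_vS^2_v$. For fixed $i$ the projections $\Delta^i_v$ are mutually orthogonal.

\begin{lem}\label{lem:path}
For every word $y$ and $i=1,2$ we have $\sum_{v\preceq y}\|\beta_vS^i_vg\|^2\lesssim\|g\|^2$.
\end{lem}

\begin{proof}
For $u\preceq y$ let $g_u=(S^i_u-S^i_{\hat u})g$, where $\hat u$ is $u$ without its last letter. If $u$ is empty, let $g_u=S^i_ug$. These functions are orthogonal, and $S^i_vg=\sum_{u\preceq v}g_u$. By \eqref{eq:average} with $G=\abs{g_u}^2$,
\[
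\|\beta_vS^i_vg\|\le\sum_{u\preceq v}2^{(\abs u-\abs v)/2}\|g_u\|.
\]
The claim follows from Young's inequality for sequences.
\end{proof}

The next estimate uses that $S_j$ retains only the positive frequencies.

\begin{lem}\label{lem:embedding}
For all $f\in L^2(\R^2)$ we have $\sum_j\|\beta_jS_jf\|^2\lesssim\|f\|^2$.
\end{lem}

\begin{proof}
Let $h=\phi^2-\mu$, so that $\abs h\le1$ and $h$ has mean zero. Telescoping along the prefixes of $j$ gives
\[
w_j=\mu^n+\sum_{v\prec j}\mu^{n-\abs v-1}w_vh(\theta_v).
\]
By \eqref{eq:lacunary}, every point $\xi$ in the spectrum of the real polynomial $w_vh(\theta_v)$ has coordinates of opposite signs, with $\abs{\xi_i}\ge\frac{39}{40}M^i_v$. On the other hand, if $G\in L^2$ has spectrum in $[0,\infty)^2$, then $G\,\overline{S_vf}$ has spectrum in $\{\xi_i\ge-M^i_v/4,\ i=1,2\}$. Hence $\int w_vh(\theta_v)G\,\overline{S_vf}=0$. Using this with $G=S_jf$ and $G=(S_j-S_v)f$, we get
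\[
\int w_vh(\theta_v)\abs{S_jf}^2=\int w_vh(\theta_v)\abs{(S_j-S_v)f}^2\le\|\beta_v(S_j-S_v)f\|^2.
\]
Since $\mu\le1/2$ and there are $2^n$ leaves,
\begin{equation}\label{eq:reduction}
\sum_j\|\beta_jS_jf\|^2\le\|f\|^2+2\sum_v\sum_{j\succ v}2^{\abs v-n}\|\beta_v(S_j-S_v)f\|^2.
\end{equation}
For $v\prec j$ write
\[
S_j-S_v=R^1R^2+S^1_vR^2+R^1S^2_v,\qquad R^i=S^i_j-S^i_v=\sum_{v\le_iy<_ij}\Delta^i_y.
\]
By \eqref{eq:tree1}, all the words $y$ in the last sum satisfy $y\succeq v$. We estimate the contributions of the three terms to \eqref{eq:reduction}.

For the first term we use $\beta_v\le1$ and Plancherel's theorem. By \eqref{eq:tree2}, the quantity $\|\Delta^1_{y_1}\Delta^2_{y_2}f\|^2$ occurs in $\|R^1R^2f\|^2$ only if $v\preceq y\preceq j$, where $y=y_1\wedge y_2$. There are $2^{n-\abs y}$ such leaves $j$. The total coefficient of this quantity is therefore at most $\sum_{v\preceq y}2^{\abs v-\abs y}\le2$, and so
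\[
\sum_v\sum_{j\succ v}2^{\abs v-n}\|\beta_vR^1R^2f\|^2\le2\|f\|^2.
\]

For the second term, note that if $y\succeq v$, then $\beta_vS^1_v\Delta^2_yf$ has spectrum in $\{M^2_y/8\le\xi_2\le KM^2_y/2\}$. No point belongs to more than two of these strips. Hence
\[
\|\beta_vS^1_vR^2f\|^2\le2\sum_{y\succeq v}\|\beta_vS^1_v\Delta^2_yf\|^2.
\]
The right-hand side does not depend on $j$. By Lemma \ref{lem:path},
\[
\sum_v\sum_{j\succ v}2^{\abs v-n}\|\beta_vS^1_vR^2f\|^2\le2\sum_y\sum_{v\preceq y}\|\beta_vS^1_v\Delta^2_yf\|^2\lesssim\sum_y\|\Delta^2_yf\|^2\le\|f\|^2.
\]
The third term is symmetric to the second.
\end{proof}

\begin{prop}\label{prop:L2}
If $f,g\in L^2(\R^2)$ have spectra in $[0,\infty)^2$, then
\[
\Big|\int\bar Bfg\Big|\lesssim\|f\|\,\|g\|.
\]
\end{prop}

\begin{proof}
The spectrum of $\beta_je_j$ lies in $\{\abs{\xi_i-M^i_j}\le M^i_j/40,\ i=1,2\}$. All frequencies of $f$ and $g$ are non-negative, so those with $\xi_i\ge KM^i_j/4$ for some $i$ do not contribute to $\int\beta_j\bar e_jfg$. In this integral we may therefore replace $f$ by
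\[
(S^1_j+\Delta^1_j)(S^2_j+\Delta^2_j)f=:S_jf+f_j,
\]
and likewise $g$ by $S_jg+g_j$. Here $\|f_j\|^2\le\|\Delta^1_jf\|^2+\|\Delta^2_jf\|^2$, whence $\sum_j\|f_j\|^2\le2\|f\|^2$, and similarly for $g$. The product $S_jf\cdot S_jg$ does not contribute either, because its spectrum lies in $\{\xi_1\le M^1_j/2\}$. Thus
\[
\Big|\int\beta_j\bar e_jfg\Big|\le\|\beta_jS_jf\|\,\|g_j\|+\|f_j\|\,\|\beta_jS_jg\|+\|f_j\|\,\|g_j\|.
\]
Sum over $j$, and apply the Cauchy--Schwarz inequality and Lemma \ref{lem:embedding}.
\end{proof}

\subsection{The slices}

\begin{prop}\label{prop:slices}
For every $x_1$ the function $U=B(x_1,\cdot)$ satisfies
\[
\frac12\le\fint_\T\abs U^2\le1,\qquad\Norm{U}{\BMO}\lesssim n^{1/2},\qquad\Norm{U}{L^t(\T)}\lesssim n^{1/2-1/t}.
\]
The last estimate holds for $1\le t<\infty$, locally uniformly in $t$.
\end{prop}

\begin{proof}
The functions $U_j=(\beta_je_j)(x_1,\cdot)$ have disjoint spectra. Hence $\fint\abs U^2=\sum_j\fint w_j=(2\mu)^n$, and the first claim follows from \eqref{eq:mu}.

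We next treat $t=1$. Define $s_j=1$ for the leaves, and recursively
\[
s_v=\phi^2(\theta_v)\big(1-(1-s_{v0})(1-s_{v1})\big).
\]
Then $s_v$ is a trigonometric polynomial in the $\theta_u$, $u\succeq v$, of degree at most $2D$ in each. Let $s$ be the function attached to the empty word. By induction $w_j\le s\le1$ for every leaf $j$. The three functions $\phi^2(\theta_v)$, $s_{v0}$ and $s_{v1}$ depend on disjoint sets of variables. So the mean $m_k$ of $s_v$, $\abs v=n-k$, satisfies
\[
m_0=1,\qquad m_{k+1}=\mu(2m_k-m_k^2)\le m_k-m_k^2/2.
\]
This gives $1/m_{k+1}\ge1/m_k+1/2$, and hence $\fint s\le2/n$. Since $\beta_j\le s^{1/2}$, we have $\abs U\le\abs Us^{1/2}+\sum_j\beta_j(1-\beta_j)$. By the Cauchy--Schwarz inequality and \eqref{eq:mu},
\[
\fint_\T\abs U\le(2/n)^{1/2}+2^n(2^{-n}-\mu^n)\lesssim n^{-1/2}.
\]

For the BMO estimate let $I$ be an interval of length $\ell$. If $\ell\ge1$, then $\fint_I\abs U^2\lesssim1$, so assume that $\ell<1$. By Bernstein's inequality, the sum of the $U_j$ with $M^2_j\le1/\ell$ has derivative $O(1/\ell)$, and so it has bounded oscillation on $I$. If any leaves remain, let $j_0$ be the $<_2$-first of them. As $\abs{U_{j_0}}\le1$, it suffices to estimate $V=\sum_{j>_2j_0}U_j$.

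Take a function $\Psi\ge1_I/\ell$ on $\R$ with $\int\Psi\lesssim1$ and spectrum in $[-1/\ell,1/\ell]$, for instance a suitable multiple of a Fej\'er kernel. For distinct leaves $j,j'>_2j_0$, all frequencies of $U_j\bar U_{j'}$ exceed $M^2_{j_0}>1/\ell$ in modulus. Therefore
\[
\fint_I\abs V^2\le\int\Psi\abs V^2=\sum_{j>_2j_0}\int\Psi w_j.
\]
For $j>_2j_0$ let $u$ be the shortest prefix of $j$ that is not a prefix of $j_0$. Then $u>_2j_0$, so $M^2_u\ge K/\ell$, and \eqref{eq:average} gives $\int\Psi w_j\lesssim2^{\abs u-n}$. There are at most $n$ possible words $u$, and each is a prefix of $2^{n-\abs u}$ leaves. Hence $\fint_I\abs V^2\lesssim n$.

The estimate for $t>1$ now follows from \eqref{eq:JN} with $A\sim n^{1/2}$.
\end{proof}

\section{Upper and lower bounds}

Fix a Schwartz function $\chi_0\ne0$ on $\R$ whose Fourier transform is non-negative and supported in $[0,1/10]$. Then $\operatorname{Re}\chi_0>0$ on $[0,2\pi]$. Put
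\[
\chi=\chi_0\otimes\chi_0\in\calS_+,\qquad b_n=\chi\bar B_n.
\]
All frequencies of $B_n$ have both coordinates at least $K/2$. Thus $b_n$ is a Schwartz function with spectrum in the open negative quadrant, and $N^\sigma_{p,q}(b_n)=0$ unless $\sigma=+$. By Proposition \ref{prop:slices} and the decay of $\chi$,
\begin{equation}\label{eq:mixed}
\Norm{\chi B_n}{(t_1,t_2)}\lesssim n^{1/2-1/t_2},\qquad1\le t_1\le\infty,\quad1\le t_2<\infty.
\end{equation}
We show that $N_{p,q}(b_n)=n^{\omega+o(1)}$ on $\calR$, where
\[
\omega=\max\Big(\frac1{p_2},\frac1{q_2'}\Big)-\frac12=\frac{\abs\delta-\rho_2}2.
\]

\begin{prop}\label{prop:bounds}
Let $(p,q)\in\calR$ and $\eps>0$. Then
\begin{equation}\label{eq:upper}
N_{p,q}(b_n)\lesssim n^{\omega+\eps}.
\end{equation}
Moreover, the functions $g_n=\bar\chi^2B_n\in\calS_+$ satisfy
\begin{equation}\label{eq:lower}
\pair{b_n}{\chi g_n}\gtrsim1,\qquad\min\big(\Norm{\chi}{p}\Norm{g_n}{q'},\ \Norm{g_n}{p}\Norm{\chi}{q'}\big)\lesssim n^{-\omega},
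\end{equation}
uniformly on compact subsets of $\calR$.
\end{prop}

We prove \eqref{eq:upper} in two steps and then turn to \eqref{eq:lower}.

\subsection{The case $p_2=q_2=2$}
Apply Proposition \ref{prop:outer} to the distribution $\bar B_n$. Together with Proposition \ref{prop:L2}, it gives for $f,g\in\calS_+$ that
\[
\abs{\pair{b_n}{fg}}=\Big|\int\bar B_nf\cdot\chi g\Big|\lesssim\Norm{f}{(p_1,2)}\Norm{\chi g}{(p_1',2)}\lesssim\Norm{f}{(p_1,2)}\Norm{g}{(q_1',2)}.
\]
The last step is H\"older's inequality, since $1/p_1'=1/q_1'+\rho_1$. Hence $N_{p,q}(b_n)\lesssim1$ in this case.

\subsection{The case of general $p_2\ge q_2$}
We first show that
\begin{equation}\label{eq:crude}
N_{p,q}(b_n)\lesssim n^{1/2-\rho_2},\qquad(p,q)\in\calR.
\end{equation}
If $\rho_2>0$, this follows from H\"older's inequality and \eqref{eq:mixed} with $t_i=1/\rho_i$. If $\rho_2=0$, we apply \eqref{eq:fefferman} in the variable $x_2$. By Proposition \ref{prop:slices},
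\[
\abs{\pair{b_n}{fg}}\lesssim n^{1/2}\Norm{\chi fg}{L^1(\R^2)}\lesssim n^{1/2}\Norm{f}{p}\Norm{g}{q'},\qquad f,g\in\calS_+.
\]

Now keep $p_1,q_1$ fixed and let $0<\vartheta<2\min(1/p_2,1/q_2')$. Define $\tilde p_2,\tilde q_2$ by
\[
\frac1{p_2}=\frac\vartheta2+\frac{1-\vartheta}{\tilde p_2},\qquad\frac1{q_2}=\frac\vartheta2+\frac{1-\vartheta}{\tilde q_2}.
\]
Then $1<\tilde q_2\le\tilde p_2<\infty$ and $\rho_2=(1-\vartheta)\tilde\rho_2$. Interpolating the previous case with \eqref{eq:crude}, we obtain
\begin{equation}\label{eq:interpolate}
N_{p,q}(b_n)\lesssim n^{(1-\vartheta)(1/2-\tilde\rho_2)}=n^{1/2-\rho_2-\vartheta/2}.
\end{equation}
Since $\rho_2=1-1/p_2-1/q_2'$, the last exponent tends to $\omega$ as $\vartheta$ increases to $2\min(1/p_2,1/q_2')$. This proves \eqref{eq:upper}.

\subsection{The lower bound}
The function $g_n$ belongs to $\calS_+$ because the frequencies of $B_n$ are large. By Proposition \ref{prop:slices},
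\[
\pair{b_n}{\chi g_n}=\int\abs\chi^4\abs{B_n}^2\gtrsim1.
\]
By \eqref{eq:mixed} we have $\Norm{g_n}{q'}\lesssim n^{1/2-1/q_2'}$ and $\Norm{g_n}{p}\lesssim n^{1/2-1/p_2}$. This gives \eqref{eq:lower} and completes the proof of Proposition \ref{prop:bounds}.

\subsection{Prescribing the type set}

\begin{lem}\label{lem:separate}
Let $\calC_0$ and $\mathcal U$ be compact convex subsets of $\calR$, with $\calC_0$ invariant under duality. Suppose that their images under $\Pi=(\rho_1,\rho_2,\delta)$ are disjoint, and let $\eta>0$. Then there are a Schwartz function $b$, with spectrum in the open negative quadrant, and $f,g\in\calS_+$ such that $\pair{b}{fg}=1$ and
\[
N_{p,q}(b)\le\eta\ \text{ on }\calC_0,\qquad\min\big(\Norm{f}{p}\Norm{g}{q'},\ \Norm{g}{p}\Norm{f}{q'}\big)\le\eta\ \text{ on }\mathcal U.
\]
\end{lem}

\begin{proof}
There is an affine function $\gamma_0+\gamma_1\rho_1+\gamma_2\rho_2+\gamma_3\delta$ that is negative on $\Pi(\calC_0)$ and positive on $\Pi(\mathcal U)$. After a small perturbation and a rescaling we may assume that $\abs{\gamma_3}=1/2$. Since $\Pi(\calC_0)$ is symmetric in $\delta$, the function
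\[
\Lambda=\gamma_0+\gamma_1\rho_1+\gamma_2\rho_2+\abs\delta/2
\]
is also negative on $\calC_0$ and positive on $\mathcal U$.

Replacing a symbol $b(x)$ by $b(x_1/s_1,x_2/s_2)$ multiplies $N_{p,q}(b)$ by $s_1^{\rho_1}s_2^{\rho_2}$. If the test functions are dilated in the same way, the quotient $\abs{\pair{b}{fg}}/(\Norm{f}{p}\Norm{g}{q'})$ is multiplied by the same factor. Let
\[
\tilde b_n(x)=n^{\gamma_0}b_n\big(n^{-\gamma_1}x_1,\ n^{-\gamma_2-1/2}x_2\big).
\]
By \eqref{eq:upper}, $N_{p,q}(\tilde b_n)\to0$ at every point of $\calR$ where $\Lambda<0$. Each point of $\calC_0$ has a relative neighbourhood in $\calR$ that is the convex hull of finitely many such points. By log-convexity and compactness, the convergence is uniform on $\calC_0$.

Let $f,g$ be the corresponding dilates of $\chi,g_n$, normalized so that $\pair{\tilde b_n}{fg}=1$. By \eqref{eq:lower}, the minimum in the statement is $\lesssim n^{-\Lambda}$, uniformly on $\mathcal U$. Take $b=\tilde b_n$ with $n$ large.
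\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the converse part remains. If $\calC=\calR$, take $b=0$. Otherwise, cover the relatively open set $\calR\setminus\calC$ by countably many compact convex subsets of it. List these as $\mathcal U_1,\mathcal U_2,\dots$, with each set repeated infinitely often. Let $\calC_k$ be the part of $\calC$ where all four reciprocal exponents lie in $[1/k,1-1/k]$. This set is compact, convex and invariant under duality. By (iii), $\calC$ is a union of fibres of $\Pi$ in $\calR$, so $\Pi(\calC_k)$ and $\Pi(\mathcal U_k)$ are disjoint. Lemma \ref{lem:separate} with $\eta=2^{-k}$ provides functions $b^k,f^k,g^k$.

The conclusions of the lemma are unchanged if the three functions are translated together. They are Schwartz functions, so by translating the triples one after another sufficiently far we can arrange that
\[
\Norm{b^k}{C^k(\{\abs x\le k\})}+\int\frac{\abs{b^k(x)}}{1+\abs x}\ud x\le2^{-k},\qquad\abs{\pair{b^l}{f^kg^k}}\le2^{-k-l}\quad(l\ne k).
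\]
Then $b=\sum_k(b^k+\overline{b^k})$ converges in $C^\infty$ on compact sets and in the sense of tempered distributions. It is real-valued.

Let $(p,q)\in\calC$. Then $(p,q)\in\calC_k$ for all large $k$. Each term of the series has finite $N_{p,q}$ by \eqref{eq:upper}, and complex conjugation does not change $N_{p,q}$. Hence $N_{p,q}(b)<\infty$.

Let $(p,q)\in\calR\setminus\calC$. Then $(p,q)\in\mathcal U_k$ for infinitely many $k$. The functions $\overline{b^l}$ have spectra in the open positive quadrant, so $\pair{\overline{b^l}}{f^kg^k}=0$ for all $l$. Thus $\abs{\pair{b}{f^kg^k}}\ge1/2$. It follows that $N^+_{p,q}(b)\ge2^{k-1}$ for infinitely many $k$, and so $N_{p,q}(b)=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), take $\calC=\{(p,p)\colon s'\le p_2\le s\}$. For (2), let $(\rho_1^0,\rho_2^0,\delta^0)$ be the coordinates of the given point, and take
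\[
\calC=\{\rho_1=\rho_1^0,\ \rho_2=\rho_2^0,\ \abs\delta\le\abs{\delta^0}\}.
\]
There are points of $\calR$ with the same $\rho_1,\rho_2$ and with $\abs{\delta^0}<\abs\delta<1-\rho_2^0$. A symbol that satisfied the condition in the table would give a bounded bi-commutator at these points too.
\end{proof}

\section{Upper and lower bounds for other singular integrals}

\begin{proof}[Proof of Theorem \ref{thm:multipliers}]
Fix unit vectors $\nu_i\in\R^{d_i}$ and put
\[
a_n(x_1,x_2)=B_n(x_1\cdot\nu_1,x_2\cdot\nu_2).
\]
Let $m_i$ be the symbol of $T_i$, and write $A_n=[T_2,[a_n,T_1]]=[T_1,[a_n,T_2]]$.

We first bound $A_n$ on $L^2$. Take the Fourier transform in the directions orthogonal to $\nu_1$ and $\nu_2$. This turns $T_i$ into the family of one-dimensional multipliers $t\mapsto m_i(t\nu_i+\xi')$, where $\xi'\perp\nu_i$. These have uniformly bounded variation, because the direction of $t\nu_i+\xi'$ runs along half of a great circle. (If $d_i=1$, there is a single jump.) Each of them is therefore a constant plus an integral of the functions $\operatorname{sgn}(t-\tau)$ against a measure in $\tau$ of bounded mass.

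The multiplier $\operatorname{sgn}(t-\tau)$ gives the operator $ie^{i\tau x}He^{-i\tau x}$. The modulations commute with the symbol and with operators in the other variable. Hence
\[
\Norm{A_n}{L^2\to L^2}\lesssim\Norm{C_{B_n}}{L^2\to L^2}=\Norm{C_{\bar B_n}}{L^2\to L^2}\lesssim1
\]
by \eqref{eq:equiv} and Proposition \ref{prop:L2}.

For $1<t<\infty$, the theorem of \cite{CRW} bounds $[a,T_2]$ on $L^t(\R^{d_2})$ by a constant times $\Norm{a}{\BMO}$. We apply it for each fixed $x_1$. Proposition \ref{prop:slices} then gives $\Norm{A_n}{L^t\to L^t}\lesssim n^{1/2}$. Interpolating with the $L^2$ bound, with $t$ close to $1$ or to $\infty$, proves the upper bound.

For the lower bound choose $\eta_i\ne0$ with $m_i(\eta_i)\ne m_i(\nu_i)$, and put
\[
\lambda=(m_1(\eta_1)-m_1(\nu_1))(m_2(\nu_2)-m_2(\eta_2))\ne0.
\]
Let $f$ be a Schwartz function of unit $L^2$ norm with spectrum in a small ball, of radius less than $1/2$, around $(\eta_1,\eta_2)$. Write $B_n=\sum_kc_ke^{ik\cdot x}$. The Fourier transform of $A_nf$ is the sum of the translates by $(k_1\nu_1,k_2\nu_2)$ of the functions $c_k\lambda_k\hat f$, where
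\[
\lambda_k(\xi)=\big(m_1(\xi_1)-m_1(\xi_1+k_1\nu_1)\big)\big(m_2(\xi_2+k_2\nu_2)-m_2(\xi_2)\big).
\]
These translates have disjoint supports. If $c_k\ne0$, then $k_i\ge K/2\ge50n$. Hence $\abs{\lambda_k-\lambda}\le\abs\lambda/2$ on the support of $\hat f$, provided that the ball is small and $n$ is large. By Plancherel's theorem,
\[
\Big|\int A_nf\cdot\overline{a_nf}\Big|\ge\frac{\abs\lambda}2\sum_k\abs{c_k}^2\ge\frac{\abs\lambda}4.
\]
Proposition \ref{prop:slices} gives $\Norm{a_nf}{L^{s'}}\lesssim n^{1/2-1/s'}$. Therefore $\Norm{A_n}{L^s\to L^s}\gtrsim n^{1/2-1/s}$ for every $s$. The transpose of $A_n$ has the same form, with $m_i(-\xi)$ in place of $m_i(\xi)$. Applying the last bound to it on $L^{s'}$ gives $\Norm{A_n}{L^s\to L^s}\gtrsim n^{1/s-1/2}$ as well.
\end{proof}

\section{Weak factorization}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
If $t\ge s_1$, we simply write $F=F\cdot1$. Conversely, suppose that the inclusion holds. With its natural norm, $H^{s_1}\odot H^{s_2}$ is a Banach space that is continuously contained in $L^1(\T^2)$. By the closed graph theorem the inclusion of $H^t$ is bounded.

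The proofs of Lemmas \ref{lem:path} and \ref{lem:embedding} and of Proposition \ref{prop:L2} use only Plancherel's theorem and the location of spectra. They therefore hold verbatim on $\T^2$. Let $P$ be the Riesz projection on $\T^2$, and consider the form
\[
\Gamma(f,g)=\fint_{\T^2}\bar B_n\,Pf\,Pg.
\]
It has norm $\lesssim1$ on $L^2\times L^2$. If $1<t_1,t_2<\infty$ and $\rho=1-1/t_1-1/t_2\ge0$, it has norm $\lesssim n^{1/2-\rho}$ on $L^{t_1}\times L^{t_2}$. This follows from Proposition \ref{prop:slices}, by H\"older's inequality when $\rho>0$ and by \eqref{eq:fefferman} when $\rho=0$.

Interpolating as in \eqref{eq:interpolate}, we find that $\Gamma$ has norm $\lesssim n^{1/s_1-1/2+\eps}$ on $L^{s_1}\times L^{s_2}$. The functional $F\mapsto\fint\bar B_nF$ on $H^{s_1}\odot H^{s_2}$ obeys the same bound. Testing it on $F=B_n\in H^t$ gives
\[
\frac12\le\fint_{\T^2}\abs{B_n}^2\lesssim n^{1/s_1-1/2+\eps}\Norm{B_n}{L^t(\T^2)}\lesssim n^{1/s_1-1/t+\eps}.
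\]
Letting $n\to\infty$ and then $\eps\to0$, we conclude that $t\ge s_1$.
\end{proof}

\end{document}
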